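\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumptions}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bH}{\mathbf H}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Non-uniqueness on a freely evolving surface]{Non-uniqueness after Blow-up for the Navier--Stokes equations on a Freely Evolving Surface}
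\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
\textsc{Abstract.} We study the incompressible Navier--Stokes equations on a closed surface in $\mathbb R^3$ that moves with the fluid and resists bending. If the normal velocity is prescribed, solutions are global and unique. We show that regularity and uniqueness both fail when the surface is free. For all positive values of the density, viscosity, bending rigidity and spontaneous curvature, we construct a smooth embedded sphere of arbitrarily small energy which, released from rest without external force, pinches at a finite time $T$. Its neck radius is comparable to $(T-t)^2|\log(T-t)|^{-4/3}$. The solution then has two different continuations. In one the neck opens again, and in the other the surface splits into two disjoint vesicles. Both are embedded strong solutions for $t\neq T$, have bounded velocity, and satisfy the energy equality across $T$. The proof combines energy estimates for time derivatives with a reduction of the neck dynamics to a Schr\"odinger equation with a point source.
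\end{quote}

\section{Introduction}
A lipid membrane flows like a two-dimensional viscous liquid and bends like an elastic shell. A standard model for it consists of the Navier--Stokes equations on an \emph{evolving surface}, driven by the Helfrich bending force \cite{HZE,AD,JOR,RNV}. The unknowns are a closed surface $\Gamma(t)\subset\mathbb R^3$, the velocity $\bu$ with which its particles move, and a pressure $p$:
\begin{equation}\label{NS}\tag{eNSH}
\begin{cases}
\rho\,\partial^\bullet\bu=\dv_\Gamma\big(2\mu E(\bu)-p\mathbf P_\Gamma\big)-k_b\big(\Delta_\Gamma H+h|\bH|^2-\tfrac12Hh^2\big)\bn,\\
\dv_\Gamma\bu=0.
\end{cases}
\end{equation}
Here $\partial^\bullet$ is the material derivative, $E(\bu)$ the rate-of-strain tensor, $\mathbf P_\Gamma$ the tangential projection and $\bn$ the inward normal. The Weingarten map is $\bH$, its trace $H$ equals $2$ on the unit sphere, and $h=H-c_0$. The density $\rho$, viscosity $\mu$, rigidity $k_b$ and spontaneous curvature $c_0$ are positive constants. Smooth solutions satisfy
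\begin{equation}\label{energy}
\frac{d}{dt}\int_{\Gamma(t)}\Big(\frac\rho2|\bu|^2+\frac{k_b}2h^2\Big)=-2\mu\int_{\Gamma(t)}|E(\bu)|^2 .
\end{equation}

Most of the analysis concerns the simpler problem in which the normal velocity is given. That problem behaves like the planar Navier--Stokes equations: solutions are global and unique on stationary surfaces \cite{SW} and on surfaces with prescribed evolution \cite{ORZ}. Error bounds were proved for trace finite elements in \cite{ORS}, and for evolving surface finite elements by Elliott and Mavrakis \cite{EM}, whose paper is our starting point. The full problem \eqref{NS} has been simulated, e.g.\ in \cite{RNV,KV}, and has a stable semidiscretization \cite{GN}. It is well-posed for short times, by Wang, Zhang and Zhang \cite{WZZ} and by Abels, Liu and Poiatti \cite{ALP}.

We ask whether \eqref{NS} determines the motion for all times. This matters in applications, since membranes do change topology. Narrow necks are well understood at equilibrium, where two equal spheres can be joined by an infinitesimal neck when $H=c_0$ \cite{SBL,FMRWZ}. We work close to this configuration and show that the equations do not decide whether the membrane divides.

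Several ideas come from critical geometric flows. The rate that we find is one of the quantized rates of the harmonic map heat flow, predicted in \cite{BHK} and proved in \cite{RS}; for Schr\"odinger maps see \cite{MRR,JXYZ}. The pairing of a higher energy with a modulation law is taken from \cite{RS,MRR}, and modulation laws that are nonlocal in time appear in \cite{BHK,DPW}. The reopening of the neck resembles reverse bubbling \cite{To,BDH}. There the energy jumps upwards, whereas here \eqref{energy} holds throughout. Pinch-off for surface diffusion was recently obtained in \cite{Wh}. We know of no earlier non-uniqueness theorem for \eqref{NS}, and of no earlier continuation of a solution through a change of topology.

\subsection{Main Results}
For all $\rho,\mu,k_b,c_0>0$ we construct a smooth embedded surface of genus zero, with arbitrarily small energy, and release it from rest. Theorem~\ref{main} establishes the following.
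\begin{itemize}
\item The solution is smooth and embedded up to a finite time $T$, at which a neck closes. The neck radius is comparable to $(T-t)^2|\log(T-t)|^{-4/3}$. The curvature and the rate of strain blow up.
\item There is a continuation in which $\Gamma(t)$ is again \emph{one} embedded sphere for $t>T$. It is a limit of solutions that stay smooth beyond $T$.
\item There is a second continuation in which $\Gamma(t)$ consists of \emph{two} disjoint embedded spheres for $t>T$.
\item Both continuations solve \eqref{NS} almost everywhere and satisfy \eqref{energy} across $T$. Their velocities are bounded, and their accelerations are bounded in $L^2$. In particular, uniqueness fails in the Leray--Hopf class, for smooth data and without forcing.
\end{itemize}

The mechanism is as follows. Near the neck the surface consists of two almost flat sheets. On each of them $Z=h-i\,\bu\cdot\bn$ solves a Schr\"odinger equation to leading order. A neck of radius $a$ acts as a point source, with $Z\approx q\log(r/a)$ and $a'\approx-\Im q$. We choose the data so that $a$ and $q$ vanish at the same time. After that time the source may either be switched on again or stay off.

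\subsection{Outline}
Sections~\ref{s2} and~\ref{s3} reduce the equations to one space dimension. Section~\ref{s4} introduces the data and the bootstrap assumptions. Section~\ref{s5} contains estimates at a fixed time, and Section~\ref{s6} the energy estimates. In Section~\ref{s7} we determine the motion of the neck and prove the main theorem. Local existence of smooth solutions is treated in the appendix.

\section{Differential geometry on surfaces of revolution}\label{s2}
By rescaling we take $\rho=k_b=1$ and $c_0=2$, and we put $\nu=4\mu$. We consider axisymmetric flows without swirl that are also symmetric under $x_3\mapsto-x_3$. The upper half of $\Gamma(t)$ has a profile $X=(r,z)$, which runs from the \emph{waist} $(a(t),0)$ to a \emph{pole} on the axis. We use three coordinates, all starting at the waist:
\[
\text{the arclength } s,\qquad dm=r\,ds,\qquad d\xi=ds/r .
\]
Since $\dv_\Gamma\bu=0$, the area coordinate $m\in[0,M]$ is a material coordinate. Both $D$ and the subscript $t$ denote the time derivative at fixed $m$. Integrals and the norm $\|\cdot\|=\|\cdot\|_{L^2}$ refer to $dm$, and $\Delta f=(rf_s)_m$. We write
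\begin{gather*}
\bt=X_s=(\cos\theta,\sin\theta),\qquad \bn=(-\sin\theta,\cos\theta),\qquad \theta(0)=\pi/2,\\
k=\theta_s,\qquad\kappa=\frac{\sin\theta}r,\qquad H=k+\kappa,\qquad b=k-\kappa,\qquad h=H-2,\\
\bu=w\bt+v\bn,\qquad A=D\bu,\qquad \omega=D\theta,\qquad e=Dr/r .
\end{gather*}
Differentiating $X_m=\bt/r$ gives $\bu_s=\omega\bn-e\bt$, so $E(\bu)$ has eigenvalues $\mp e$. It also gives
\begin{gather}
(r\sin\theta)_m=H\cos\theta,\qquad\theta_\xi=rH-\sin\theta,\qquad(r^2b)_m=rH_s,\label{geo}\\
v_s=\omega-kw,\qquad e=\frac{w\cos\theta}r-\kappa v,\qquad(rw)_m=Hv,\qquad v_t=A\cdot\bn-w\omega,\label{kin1}\\
(r\omega)_m=H_t-be,\qquad(r^2e)_m=-\omega\sin\theta,\qquad D\kappa=\frac{\omega\cos\theta}r-\kappa e.\label{kin2}
\end{gather}
The commutators are $[D,\partial_s]=e\partial_s$ and $[D,\partial_\xi]=2e\partial_\xi$. At the waist, $v(0)=-a'$.

For a symmetric vector field $\varphi=(\varphi^r,\varphi^z)$ put
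\[
\alpha(\varphi)=\bt\cdot\varphi_s,\qquad\beta(\varphi)=\bn\cdot\varphi_s,\qquad\gamma(\varphi)=\varphi^r/r .
\]
Then $\dv_\Gamma\varphi=\alpha+\gamma=(r\varphi\cdot\bt)_m-H\varphi\cdot\bn$. If $\varphi$ does not depend on time,
\begin{equation}\label{transport}
D\alpha=e\alpha+\omega\beta,\qquad D\beta=e\beta-\omega\alpha,\qquad D\gamma=-e\gamma .
\end{equation}
We write $\alpha_j,\beta_j,\gamma_j$ for $\varphi=D^j\bu$, and $Q_j=-\alpha_j-\gamma_j$. For example $\beta_1=D\omega-2e\omega$, $\gamma_1=De+e^2$ and $Q_1=\omega^2-2e^2$.

\section{Variational formulation}\label{s3}
Introduce the tensions $\sigma=-p-2\mu e$ and $P=\sigma+\frac12h^2-hk$. The momentum equation becomes
\begin{equation}\label{mom}
A\cdot\bt=\sigma_s-\frac{\nu e\cos\theta}{r},\qquad A\cdot\bn=-(rH_s)_m+PH+(hb+\nu e)\kappa .
\end{equation}
Equivalently $A=\big(r(P\bt-H_s\bn)\big)_m-r^{-1}(P+hb+\nu e)\,(1,0)$, that is,
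\begin{equation}\label{weak}
\int A\cdot\varphi=-\int\Big(P\,\alpha(\varphi)-H_s\,\beta(\varphi)+(P+hb+\nu e)\,\gamma(\varphi)\Big).
\end{equation}
Here and in Section~\ref{s6}, the mirror symmetry removes all boundary terms at the waist. The choice $\varphi=X$ and the definition of $Q_1$ give
\begin{equation}\label{mean}
\int(2\sigma-2h+\nu e)=-\int A\cdot X,\qquad(rA\cdot\bt)_m=HA\cdot\bn-Q_1 .
\end{equation}
The complex unknown $Z=h-iv$ and its flux $\fq=r(H_s-i\omega)$ satisfy
\begin{equation}\label{schr}
Z_t=i\fq_m+\cR,\qquad r^2Z_m=\fq+irkw,\qquad\cR=be-i\big(PH+(hb+\nu e)\kappa-w\omega\big).
\end{equation}
Our energies are
\[
E_j=\|D^j\bu\|^2+\|D^jH\|^2,\qquad j=1,2.
\]

By \cite[Theorem 2.3]{ALP}, a smooth closed connected embedded surface with a smooth divergence-free velocity has a unique local solution with surface in $H^5$ and velocity in $H^3$. We use this theorem only for uniqueness of smooth solutions. The next lemma is proved in the appendix.

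\begin{lemma}[Smooth solutions]\label{local}
Smooth, axisymmetric, swirl-free and divergence-free data of genus zero have a smooth local solution with the same symmetries. On a bounded time interval, all its derivatives are bounded in terms of the data and of the supremum of $\|\bH\|_{L^\infty}+\|\bu\|_{W^{1,\infty}}+\|p\|_{L^\infty}$. The solution continues as long as this quantity is bounded.
\end{lemma}

By compactness and uniqueness, embedded solutions depend continuously on the data.

\begin{definition}\label{strong}
A \emph{strong solution with singular time $T$} on $[t_0,t_1]$ consists, for $t\ne T$, of closed embedded surfaces $\Gamma(t)$ of class $H^4$, with $\bu\in H^2$ and $p\in H^1$, that satisfy \eqref{NS} almost everywhere. We also require that the position, the velocity and $H$, as functions of the material point, are Lipschitz maps from the whole interval $[t_0,t_1]$ to $L^2(\Gamma(t_0))$.
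\end{definition}

The last condition excludes any impulse at time $T$. It makes the energy Lipschitz in time, and testing with $\bu$ gives \eqref{energy} for almost every $t$.

\section{Setup: initial data and bootstrap assumptions}\label{s4}
We place the singular time at $t=0$ and start at $t=-\tau_0$, with $\tau_0$ small. We first construct smooth solutions that narrowly avoid the singularity. For $0<\eps\le\tau_0^2$ let
\[
\tau=\eps+|t|,\qquad L=|\log\tau|,\qquad L_0=|\log\tau_0|,\qquad g=\tfrac23L_0^{1/3}L^{-4/3},\qquad x=1+t/\tau_0 .
\]
The strength of the point source is measured at $m=\tau^3$:
\[
q(t)=q_0(t)=\fq(\tau^3,t),\qquad q_1(t)=(D\fq)(\tau^3,t).
\]

\subsection{Initial data}
For $\Re\zeta>0$ let $G(m,\zeta)=(2\zeta)^{-1}\exp(-m/2\zeta)$. This is the planar heat kernel in the area coordinate, so $\partial_\zeta G=(2mG_m)_m$ and $\int_0^\infty G\,dm=1$. We have
\[
\int_0^\infty m^j\exp(-m/4)\,G\,dm=\frac{j!\,(2\zeta)^j}{(1+\zeta/2)^{j+1}}.
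\]
Let $\lambda\in\mathbb R^3$ with $|\lambda|\le L_0^{-1/2}$. There is then a real combination $\psi_\lambda$ of the functions $m^j\exp(-m/4)$, $j=2,3,4$, such that
\[
\widehat\psi_\lambda(\zeta):=\int_0^\infty\psi_\lambda G\,dm=\frac{\zeta^2(1+\zeta^2+\lambda_1+\lambda_2\zeta)}{(1+\zeta/2)^5}.
\]
Put $F_\lambda(x)=\widehat\psi_\lambda(ix)$ and $\Lambda(x)=\int_x^1\Im F_0$. Since $5\arctan\frac12<\pi$,
\[
F_0(1)=0,\qquad\Im F_0>0\ \text{on }(0,1),\qquad c_*:=-\tfrac12\Im F_0'(1)>0 .
\]
Hence $\Lambda(x)\asymp(1-x)^2$ on $[0,1]$. For $t\le0$ the solution will follow the reference values
\begin{equation}\label{ref}
q_*=g\tau_0F_0(x),\qquad a_*=g\big(\tau_0^2\Lambda(x)+\eps^2\big)\asymp g\tau^2 .
\end{equation}

At $t=-\tau_0$ we take $\bu=0$ and $a=a_*+g\tau_0^2\lambda_3$. We construct the profile from the waist by prescribing $h=\tau_0\psi_\lambda(m/\tau_0)$, cut off smoothly between $m=\frac1{200}$ and $m=\frac1{100}$. By \eqref{geo}, near $r=\frac14$ we have $r\sin\theta=r^2+c$ with a constant $c=O(\tau_0^2)$. We cut $c$ off between $r=\frac14$ and $r=\frac12$, and continue the profile as a unit circle. The result is a smooth embedded dumbbell. It depends smoothly on $\lambda$ and $\eps$, up to $\eps=0$, and it has $M=2+o(1)$ and $\|h\|^2\ls\tau_0^3$.

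\subsection{Bootstrap assumptions}
Let $\delta_*$ be a small absolute constant, and let $C_1$ be large depending only on $F_0$. A further constant $K$ is fixed in Lemma~\ref{E2}.

\begin{assumption}\label{A1}
$\|Z\|_{L^\infty}\le\delta_*$, \ $E_1\le1$, \ $|Z(0)|\le\tau$, \ $|q|\le C_1g\tau$, \ and \ $C_1^{-1}g\tau^2\le a\le C_1g\tau^2$.
\end{assumption}

\begin{assumption}[for $t\le0$ only]\label{A2}
$E_2\le B^2:=L^K/\tau$, \ $\|Z_t\|_{L^\infty}\le\tau^{-1/2}$, \ $|Z_t(0)|\le1$, \ and \ $|q_1|\le C_1g$.
\end{assumption}

Here $Z(0)$ is the value at the waist. Note that $L^{-2}\tau^2\le a\le\tau^2$. The symbol $L^C$ denotes a power of $L$ whose exponent is \emph{independent of $K$}, while $\cL$ denotes a power whose exponent may depend on $K$. No constant depends on $\tau_0$, $\eps$ or $\lambda$. We choose $\tau_0$ last, and $o(1)$ refers to $\tau_0\to0$ unless stated otherwise.

\begin{lemma}[Initial bounds]\label{init}
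At $t=-\tau_0$ we have $E_1\ls\tau_0$, $E_2\ls\tau_0^{-1}$ and $Z_t=i(2mh_m)_m+O(\tau_0^{1/2})$. For $K\ge1$, Assumptions~\ref{A1} and~\ref{A2} hold strictly.
\end{lemma}
\begin{proof}
Since $\bu=0$, we have $H_t=0$ and $\dv_\Gamma A=0$. By \eqref{mom}, $\tilde\sigma=\sigma+\frac12H^2-2$ solves
\[
\Delta\tilde\sigma-H^2\tilde\sigma=H_s^2+O\big(|h|(1+|\bH|^2)\big).
\]
As $h=O(m^2/\tau_0)$ at the waist, the right-hand side has $L^1$ norm $O(\tau_0^2)$. It vanishes near the pole. Hence $\|\tilde\sigma\|_{L^1}+|r\tilde\sigma_s|\ls\tau_0^2$, and so $|\tilde\sigma|\ls L_0\tau_0^2$.

This gives the formula for $Z_t$ and the bound for $E_1$. Near the waist it gives $|A\cdot\bn|\ls L_0\tau_0^2+r^2/\tau_0$. It also gives $|Z_t(0)|+|q_1|\ls\tau_0$, while $|Z(0)|+|q|\ls\tau_0^2$.

Next, $H_{tt}=(\Delta+|\bH|^2)(A\cdot\bn)+H_sA\cdot\bt$. The leading term $-\Delta^2h$ has norm $O(\tau_0^{-1/2})$, and $\||\bH|^2A\cdot\bn\|\ls1+L_0\tau_0^2/a\ls L_0^3$. Finally, $A_t$ is the $L^2$ projection of $-\nu r^{-1}\gamma_1\,(1,0)$ onto divergence-free fields. Hence $\|A_t\|\le\nu\|\gamma_1/r\|\ls L_0^3$.
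\end{proof}

\section{Estimates at a fixed time}\label{s5}
In this section Assumptions~\ref{A1} hold. Let $\Sigma_-$ be the part of the profile from the waist to the first point with $r=\frac12$, and let $\Sigma_+$ be the rest. Put $\varrho=r$ on $\Sigma_-$ and $\varrho=1$ on $\Sigma_+$. Define
\[
\varpi=a/\varrho^2,\qquad W=1+\tau/\varrho,\qquad\mathcal F=\{\omega,\ e,\ H_s,\ P,\ hb\}.
\]
We often use that $W\ls L^2/\tau$ and $\|W^2\|\ls L^2$.

\begin{lemma}[Geometry]\label{geom}
The surface is embedded. On $\Sigma_+$ we have $r^2\asymp M-m$ and $|k|+|\kappa|\ls1$. On $\Sigma_-$,
\begin{gather*}
r\asymp a\exp\xi,\qquad r^2\asymp a^2+m,\qquad\kappa\asymp1+\varpi,\\
\sin\theta=\sech\xi+O(r),\qquad|2m-r^2|\ls a^2(1+\xi)+r^4 .
\end{gather*}
\end{lemma}
\begin{proof}
By \eqref{geo}, $d(r\sin\theta)/dr=rH$ where $\cos\theta\ne0$. Thus $\sin\theta=a/r+(1+O(\delta_*))(r-a^2/r)$ on the arc that leaves the waist, and $\sin\theta=(1+O(\delta_*))r$ on the arc that leaves the pole. Both formulas hold until $r$ is close to $1$. As $M=2+o(1)$, the remaining arc is short. So $z$ increases along the profile, and the claims on $\Sigma_+$ and on $\kappa$ follow.

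The catenoid angle $\theta_c=\arcsin(\sech\xi)$ solves $\theta_\xi=-\sin\theta$. On $\Sigma_-$ we have $\cos\theta\ge0$, and $\cos\theta\ge\frac12$ for $r\ge2a$. Subtracting the two equations therefore gives $\theta-\theta_c=O(r)$. The remaining claims follow by integrating $(\log r)_\xi=\cos\theta$ and $(2m-r^2)_m=2(1-\cos\theta)$.
\end{proof}

On $\Sigma_-$ the vector $V=(v,r\omega,h,rH_s)$ solves
\begin{equation}\label{ode}
\begin{aligned}
v_\xi&=r\omega-rkw,&(r\omega)_\xi&=r^2b\kappa\,v-rbw\cos\theta+r^2H_t,\\
h_\xi&=rH_s,&(rH_s)_\xi&=r^2b\kappa\,h-\nu r^2\kappa^2v+\nu r\kappa w\cos\theta+r^2(PH-A\cdot\bn),
\end{aligned}
\end{equation}
with $\omega=H_s=0$ at $\xi=0$. Up to errors $O(a+r^2)$ we have $r^2b\kappa=-2\sech^2\xi$ and $r^2\kappa^2=\sech^2\xi$. So \eqref{ode} is a perturbation of
\begin{equation}\label{model}
v''+2\sech^2\!\xi\;v=0,\qquad h''+2\sech^2\!\xi\;h=-\nu\sech^2\!\xi\;v .
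\end{equation}
The propagator of \eqref{model} from $\xi'$ to $\xi\ge\xi'$ is $O(1+\xi-\xi')$. The even solution of the first equation is $1-\xi\tanh\xi$. Hence the even solutions of \eqref{model} satisfy
\begin{equation}\label{slope}
Z=q_\infty\xi+O(|Z(0)|),\qquad Z'=q_\infty+O\big(|Z(0)|(1+\xi)\sech^2\xi\big),
\end{equation}
where $q_\infty=-h(0)+c\nu v(0)+iv(0)$ and $c$ is a real constant. In particular $|q_\infty|\asymp|Z(0)|$.

\begin{lemma}[First order bounds]\label{first}
There is a bounded number $\sigma_*(t)$ such that on $\Sigma_-$
\begin{gather}
|Z|\ls|Z(0)|(1+\xi)+r,\qquad|\fq|\ls|Z(0)|+r,\qquad|A\cdot\bt|\ls L^3,\label{f1}\\
|\sigma-\sigma_*|\ls\tau(1+\xi)\varpi+\tau L^2+r,\label{f2}\\
Z=q\log(r/a)+O\big(g\tau+r^2+r\|(A,H_t)\|_{L^2(0,m)}\big).\label{f3}
\end{gather}
Moreover $|Z(0)|\ls g\tau$ and $a'=-\Im q+O(\tau^{5/4})$. On the whole profile, for $f\in\mathcal F$,
\begin{equation}\label{f4}
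|f|\ls W,\qquad\|f_s/W\|+\|(|\omega|+|e|)/(rW)\|\ls L^C .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{kin1}, $|w|\ls r$. So the difference between \eqref{ode} and \eqref{model} is a source bounded by
\[
a+r^2+r^2(|H_t|+|A|+|P|),
\]
and $P$ does not occur in the first line of \eqref{ode}. We use Duhamel's formula together with
\[
\int_0^\xi(1+\xi-\xi')\,r^2|f|\,d\xi'\ls r\|f\|_{L^2(0,m)} .
\]

We begin with $v$ and $r\omega$, for which this gives \eqref{f1}. Consequently $|w|\ls r(\tau(1+\xi)+r)$ and
\begin{equation}\label{ebound}
|e|\ls\big(|Z(0)|(1+\xi)+r\big)(1+\varpi)\ls W .
\end{equation}
On $\Sigma_+$ we integrate \eqref{kin1} and \eqref{kin2} from the pole and find $|\omega|\ls1$ and $|e|\ls r$.

Next, \eqref{mean} gives $|A\cdot\bt|\ls1+\tau^2L/\varrho$. Let $\sigma_*$ be the value of $\sigma$ at $r=\tau$ on $\Sigma_-$. Integrating the first equation in \eqref{mom} yields \eqref{f2}, and $|\sigma_s|\ls1$ on $\Sigma_+$. The first identity in \eqref{mean} bounds $\sigma_*$.

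Now $r^2|P|\ls a+\tau r+r^2$, so \eqref{f1} also holds for $h$ and $rH_s$. More precisely, $V$ differs from the even solution of \eqref{model} with the same initial value by
\[
O\big(\tau^2L^2+r^2+r\|(A,H_t)\|_{L^2(0,m)}\big).
\]
At $m=\tau^3$ this gives $q=q_\infty+O(\tau^{3/2})$. Then \eqref{slope} yields \eqref{f3} and the claims on $Z(0)$ and $a'$. On $\Sigma_+$, \eqref{mom} and \eqref{geo} give $|H_s|\ls1$ and $|b|\ls r$. This completes the proof that $|f|\ls W$.

Finally, \eqref{geo}, \eqref{kin2} and \eqref{mom} give $|f_s|\ls|A|+|H_t|+W/r$ on $\Sigma_-$. On $\Sigma_+$ they give $|f_s|\ls1+|A|+|H_t|+(|\omega|+|H_s|)/r$, and Hardy's inequality bounds the last term in $L^2$.
\end{proof}

\begin{lemma}[Second order bounds]\label{second}
Suppose that Assumptions~\ref{A2} hold as well. Then on $\Sigma_-$
\begin{equation}\label{g1}
|Z_t|\ls L^C(1+rB),\qquad Z_t=q_1\log(r/a)+O(g+L^CrB).
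\end{equation}
For $f\in\mathcal F$,
\begin{equation}\label{g2}
|Df|\ls L^C(\varrho^{-1}+B),\qquad\|(Df)_s/W\|+\|(|D\omega|+|De|)/(rW)\|\ls L^C/\tau .
\end{equation}
Moreover $|Z_t(0)|\ls g$, \ $\|Z_t\|_{L^\infty}\ls\cL\tau^{-1/4}$, \ $\|Z_{tt}\|\ls L^CB$, \ and \ $q'=q_1+O(L\tau)$.
\end{lemma}
\begin{proof}
We differentiate the previous proof in time. By \eqref{kin1} and \eqref{kin2}, on $\Sigma_-$ we have $|D(rw)|\ls r^2\tau^{-1/2}$ and $|D\kappa|\ls W/r$.

Apply $D$ to \eqref{ode}. The commutator contributes $2eV_\xi$. The coefficients $r^2\kappa^2=\sin^2\theta$ and $r^2b\kappa=rH\sin\theta-2\sin^2\theta$ contribute $O(|\omega||Z|\sin\theta)$ and smaller terms. By \eqref{f1} and \eqref{ebound}, $DV$ therefore solves the first order form of \eqref{model} with a source bounded by
\[
\frac{|Z(0)|^2}a(1+\xi)\sech^2\xi+L^C\big(\tau+r^2\tau^{-1/2}\big)+r^2\big(|H_{tt}|+|A_t|+|DP|\big).
\]
Here $|Z(0)|^2/a\ls g$, and $DP$ is again absent from the first line.

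It follows that $|v_t|+|D(r\omega)|\ls L^C(1+rB)$ on $\Sigma_-$. Then \eqref{kin1} gives $|De|\ls L^C(\varpi+B)$. On $\Sigma_+$ we integrate from the pole and obtain, in this order,
\[
|\omega|/r+|De|\ls B,\qquad|D\omega|+\|D\omega/r\|\ls B,\qquad|De|\ls rB,\qquad|D(A\cdot\bt)|\ls B .
\]

Next we differentiate $\sigma_m=A\cdot\bt/r+\nu e\cos\theta/r^2$ and the first identity in \eqref{mean}. Using $\int_{\Sigma_-}|A_t|/r\ls L^{1/2}B$, we find $|D\sigma|\ls L^C(\varpi+B)$. Hence $r^2|DP|\ls L^C(\tau+r^2B)$. The second line of \eqref{ode} now gives $|H_t|+|D(rH_s)|\ls L^C(1+rB)$ on $\Sigma_-$. On $\Sigma_+$ we get $|DH_s|+\|DH_s/r\|\ls L^CB$ and $|Db|\ls L^CrB$. This proves the first bounds in \eqref{g1} and \eqref{g2}.

The second bound in \eqref{g2} follows by differentiating the formulas for $f_s$. On $\Sigma_-$ they give $|(Df)_s|\ls|A_t|+|H_{tt}|+L^CW/(\tau r)$, and on $\Sigma_+$ the bounds just listed suffice.

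The first source term contributes a solution of the form \eqref{slope}, with slope and constants of size $O(g)$. The other sources contribute $O(L^C(\tau+rB))$. Evaluating at $m=\tau^3$ gives $|Z_t(0)|\ls|q_1|+g$ and the expansion in \eqref{g1}.

For $\varrho\ge\tau^{1/2}$ we have $|\partial_sZ_t|\ls L^CB$. Interpolation with $\|Z_t\|\ls1$ bounds $\|Z_t\|_{L^\infty}$. The bound for $Z_{tt}$ follows from \eqref{kin1}. Finally, $|\fq_m|\ls L/\tau$ at $m=\tau^3$ by \eqref{schr}, which gives the formula for $q'$.
\end{proof}

\section{Stability estimates}\label{s6}
Let $j=1$ under Assumptions~\ref{A1}, or $j=2$ under both sets of assumptions. We call a quantity \emph{admissible} if, for every $\delta>0$, it is bounded by
\[
\delta\|\gamma_j\|^2+C_\delta L^C\tau^{2-2j}.
\]
Note that $E_j\le\tau^{2-2j}$.

Give $D^if$, for $f\in\mathcal F$, the weight $i+1$. We write $R$ for any polynomial of weight $j+1$ in the $D^if$ with $i\le j-1$, in which every monomial contains a factor $D^i\omega$ or $D^ie$. The coefficients may be smooth functions of $\theta$. By \eqref{f4} and \eqref{g2},
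\begin{equation}\label{R}
|R|\ls L^C\tau^{1-j}W^2,\qquad\|R\|+\big\|(|R_s|+|R|/r)/W^2\big\|\ls L^C\tau^{1-j}.
\end{equation}
By \eqref{transport} we have $\beta_j=D^j\omega+R$, $\gamma_j=D^je+R$ and $Q_j=R$.

The next lemma says that the dissipation controls the motion near the neck.

\begin{lemma}[Korn-type inequality]\label{korn}
We have $\|W^2D^j\bu\|\ls L^C(\|\gamma_j\|+\tau^{1-j})$. If $R$ satisfies \eqref{R}, then the integrals $\int R\alpha_j$, $\int R\beta_j$ and $\int R\gamma_j$ are admissible.
\end{lemma}
\begin{proof}
Let $\varphi=D^j\bu$. Then $(r\varphi\cdot\bt)_m=H\varphi\cdot\bn-Q_j$, and $\varphi\cdot\bt=0$ at the waist. By Hardy's inequality, $\|\varphi\cdot\bt/r\|\ls\|\varphi\|+\|Q_j\|$. Now use $\kappa\,\varphi\cdot\bn=r^{-1}\cos\theta\,\varphi\cdot\bt-\gamma_j$, together with $W^2\ls L^2\kappa\le L^2/r$ on $\Sigma_-$. For the second claim, integrate by parts in the first two integrals and apply \eqref{R}.
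\end{proof}

\begin{lemma}[Energy identity]\label{identity}
There is a function $I_j$ with $|I_j|\ls L^C\tau^{3-2j}$ such that
\[
\frac12\frac{d}{dt}E_j+\nu\|\gamma_j\|^2=\int D^jP\;Q_j+\frac{d}{dt}I_j+\text{admissible terms}.
\]
\end{lemma}
\begin{proof}
Write $D^j(hb)=bD^jH+S$. On $\Sigma_-$ we have $|h|\ls LrW$ and $|D\kappa|\ls W/r$. For $j=2$ we also have $|Dh|\ls L^CrW/\tau$ and $|D^2\kappa|\ls L^CW/(\tau r)$. Since $b=H-2\kappa$, these bounds, with \eqref{f4} and \eqref{g2} on $\Sigma_+$, give $\|S\|\ls L^C\tau^{1-j}$.

Differentiating \eqref{weak} $j$ times by means of \eqref{transport} yields
\begin{equation}\label{weakj}
\int D^jA\cdot\varphi=-\int\Big(D^jP\,\dv_\Gamma\varphi-(D^jH)_s\,\beta+(bD^jH+\nu\gamma_j+S)\gamma+R\alpha+R\beta+R\gamma\Big),
\end{equation}
where $\alpha,\beta,\gamma$ are evaluated at $\varphi$. Take $\varphi=D^j\bu$ and integrate the second term by parts. By Lemma~\ref{korn} it remains to treat $\int D^jH\,J_j$, where
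\begin{equation}\label{J}
J_j:=D^{j+1}H-(r\beta_j)_m-b\gamma_j .
\end{equation}
From \eqref{kin2} we compute
\begin{align*}
J_1&=4eDH-4He^2+r^{-1}\big((10e^2-3\omega^2)\sin\theta-8e\omega\cos\theta\big),\\
J_2&=DJ_1+\big(r(2e\beta_1-\omega\alpha_1)\big)_m+(Db-be)\gamma_1 .
\end{align*}
We remove the spatial derivatives from $J_2$ with \eqref{kin2} and \eqref{J}. In both cases
\[
J_j=(2j+2)\,eD^jH+\sum_{i<j}\Pi_{j+1-i}\,D^iH+R/r .
\]
Here $\Pi_n$ is a polynomial of weight $n$, and both $\Pi_n$ and $R$ involve only $D^i\omega$ and $D^ie$ with $i\le j-1$.

Let $\chi$ be a smooth function of $m/\tau^2$, equal to $1$ for $m\le\tau^2$ and to $0$ for $m\ge2\tau^2$. By \eqref{R} we have $\|(1-\chi)J_j\|\ls L^C\tau^{1-j}$, so this part of the integral is admissible. For the other part put $\tilde h=D^{j-1}h$ and $I_j=\int\chi\tilde hJ_j$. Then
\[
\int\chi D^jH\,J_j=\frac d{dt}I_j-\int\chi_t\tilde hJ_j-\int\chi\tilde h\,DJ_j .
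\]
On $\{m\le2\tau^2\}$ we have $|\tilde h|\ls L^C\tau^{2-j}$. Also $\int W^2/r\ls L^2$ there, so $\|J_j\|_{L^1}\ls L^C\tau^{1-j}$ on this set. This bounds $I_j$ and shows that the term with $\chi_t$ is admissible.

On the same set, $\tilde h/r$ obeys the bounds of a factor of weight $j$. The terms of $\int\chi\tilde hDJ_j$ are of three kinds.
\begin{itemize}
\item $D$ falls on a factor $D^{j-1}\omega$ or $D^{j-1}e$ and produces $\beta_j+R$ or $\gamma_j+R$. The coefficient of $\beta_j$ satisfies \eqref{R}. The coefficient of $\gamma_j$ has norm at most $L^C\tau^{1-j}$.
\item $D$ falls on $D^jH$. By \eqref{J} we obtain a multiple of $\int\chi\tilde he\,(b\gamma_j+J_j)-\int(\chi\tilde he)_s\beta_j$. Since $re_s=-\omega\sin\theta-2e\cos\theta$, the coefficient $(\chi\tilde he)_s$ satisfies \eqref{R}. Also $|\tilde he|\ls L^C\tau^{1-j}$ and $\|b\|\ls1$.
\item All other integrands are bounded by $L^C\big(\tau^{2-2j}W^2/r+\tau^{1-j}W|D^jH|\big)$.
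\end{itemize}
All three kinds are admissible.
\end{proof}

\begin{lemma}[Before the singular time]\label{E2}
If both sets of assumptions hold on $[-\tau_0,t]$, then $E_2(t)\ls L^C/\tau$. We fix $K$ larger than this exponent $C$.
\end{lemma}
\begin{proof}
We have $\int D^2P\,Q_2=\frac d{dt}\int DP\,Q_2-\int DP\,DQ_2$. The monomials of $Q_2$ are $fDf'$ and $ff'f''$, with factors $\omega$ or $e$.

In $\int DP\,DQ_2$, the terms with $D^2f'$ are covered by Lemma~\ref{korn}. The others are bounded by
\[
L^C\int\big((\varrho^{-1}+B)^3+\tau^{-2}W^4\big)\ls L^C\tau^{-2}.
\]
In $\int DP\,Q_2$ we replace $Df'$ by $\beta_1$ or $\gamma_1$, up to quadratic terms, and integrate by parts. This gives the bound $L^C\tau^{-1}(1+\|W^2A\|)$. By \eqref{f1} and \eqref{g1}, $\|W^2A\|\ls L^C$. Now integrate Lemma~\ref{identity} in time and use Lemma~\ref{init}.
\end{proof}

For $t>0$ we have no bound for $E_2$ that is uniform in $\eps$. The following estimate replaces it.

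\begin{lemma}[Across the singular time]\label{across}
Let $0<t_1\le\tau_0^2$ and $|t_2|\le t_1$. Suppose that Assumptions~\ref{A1} hold on $[-\tau_0,t_2]$ and Assumptions~\ref{A2} on $[-\tau_0,-t_1]$. With $\tau_1=\tau(t_1)$ and $\cL$ evaluated at $t_1$,
\[
\|(A,H_t)(t_2)-(A,H_t)(-t_1)\|^2+\|(A,H_t)(t_2)\|_{L^2(0,\tau_1)}^2\ls\cL\tau_1 .
\]
\end{lemma}
\begin{proof}
Let $\chi_1$ be a smooth function of $m/\tau_1$, equal to $0$ for $m\le\tau_1$ and to $1$ for $m\ge2\tau_1$. Put
\[
(\Phi,\Psi)=\chi_1(A,H_t)(-t_1),\qquad\cD(t)=\|A-\Phi\|^2+\|H_t-\Psi\|^2 .
\]
By \eqref{f1} and \eqref{g1}, $\cD(-t_1)\ls\cL\tau_1$. It suffices to prove the same bound at $t_2$. On the support of $\chi_1$ we have $W\ls1$ for $|t|\le t_1$.

We claim that for $t\in[-t_1,t_2]$
\begin{equation}\label{H2}
\|(r\beta(\Phi))_m\|+\|(r\Psi_s\bn)_m\|\ls\cL\tau_1^{-1/2},\qquad\|\gamma(\Phi)\|\ls\cL .
\end{equation}
At $t=-t_1$ this follows from Lemma~\ref{second}, from \eqref{J} with $j=1$, and from the time derivative of the second equation in \eqref{mom}. For $\gamma(\Phi)$ we use the Hardy inequality in the proof of Lemma~\ref{korn}. At later times $\theta$ and $\log r$ have changed by $\int\omega\,dt$ and $\int e\,dt$. These changes are $O(\cL\tau_1)$ in the norms of \eqref{f4}, so by \eqref{g2} they alter \eqref{H2} by $O(\cL)$.

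By \eqref{weakj} and \eqref{J} with $j=1$,
\[
\frac d{dt}\int(A\cdot\Phi+H_t\Psi)=-\int DP\,\dv_\Gamma\Phi+\int\big((H_t)_s\,\beta(\Phi)-\beta(A)\Psi_s\big)+\dots,
\]
where the omitted terms are admissible or $O(\cL L^C)$. The second integral does not change if we replace $(A,H_t)$ by $(A-\Phi,H_t-\Psi)$. After an integration by parts, \eqref{H2} bounds it by $\cL\tau_1^{-1/2}\cD^{1/2}$.

We subtract this identity from that of Lemma~\ref{identity}. The pressure terms combine to $\int DP\;\Theta$, where $\Theta=\dv_\Gamma(\Phi-A)=Q_1+\dv_\Gamma\Phi$. With the time-independent function $P^0=\chi_1P(t_2)$ we write
\[
\int DP\;\Theta=\frac d{dt}\int(P-P^0)\Theta-\int(P-P^0)D\Theta .
\]
Now $D\Theta$ consists of cubic terms in $\omega,e$, and of the quantities $\beta_1,\gamma_1,\alpha(\Phi),\beta(\Phi),\gamma(\Phi)$ multiplied by $\omega$ or $e$. The proof of \eqref{f4} gives $|P^0|\ls1$ and $\|P^0_s\|\ls\cL$. So the last integral is treated as in Lemma~\ref{korn}, and is bounded by $\delta\|\gamma_1\|^2+C_\delta\cL L^C$.

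At $t=-t_1$ the function $\Theta$ vanishes for $m\ge2\tau_1$, and at $t=t_2$ so does $P-P^0$. On $\{m\le2\tau_1\}$ we have $|P-P^0|\ls W$ and $|\Theta|\ls W^2+\cL$. Both boundary terms are therefore $O(\cL\tau_1)$. Since $\int_{-t_1}^{t_1}L^C\,dt\ls\cL\tau_1$, we arrive at
\[
\cD(t_2)\ls\cL\tau_1+\cL\tau_1^{-1/2}\int_{-t_1}^{t_2}\cD^{1/2}\,dt .
\]
The same inequality holds at all earlier times in $[-t_1,t_2]$. Taking the supremum finishes the proof.
\end{proof}

\section{Analysis of the neck}\label{s7}
\subsection{The point source}
Define the Gaussian averages $y_j(t,\zeta)=\int D^jZ\;G(\cdot,\zeta)$ for $j=0,1$.

\begin{lemma}\label{source}
Fix $n$. Let $\tau\le\vartheta\le2\tau_0$ and $\ell=|\log\vartheta|$. Suppose that $\vartheta\ell^{-n}\le\Re\zeta\le|\zeta|\le\vartheta\ell^n$. Then
\begin{equation}\label{point}
\partial_ty_j-i\partial_\zeta y_j=-\frac{iq_j}{2\zeta}+\Xi_j(t)+O(\vartheta^{1/5-j}),\qquad\Xi_0=-2i\sigma_*,\quad\Xi_1=0 .
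\end{equation}
For $j=0$ this holds under Assumptions~\ref{A1}, and it also holds for $\zeta=\vartheta^{1/2}$. For $j=1$ it holds under both sets of assumptions, provided $\tau\ge\vartheta\ell^{-n}$.
\end{lemma}
\begin{proof}
Up to powers of $\ell$, we have $|G|\ls|\zeta|^{-1}$, $\|G\|_{L^1}\ls1$ and $\|G_m\|_{L^1}\ls|\zeta|^{-1}$, and $G$ is negligible outside $m\ls|\zeta|$. Let $m_1=\tau^3$. By \eqref{schr} and integration by parts, up to a negligible term at the pole,
\[
\partial_ty_0-i\partial_\zeta y_0=-iqG(m_1)+\int_0^{m_1}(Z_tG+2imZ_mG_m)+i\int_{m_1}^M(2mZ_m-\fq)G_m+\int_{m_1}^M\cR G .
\]
We may replace $G(m_1)$ by $1/(2\zeta)$. The first integral is $O(\ell^C\tau^{3/2}/|\zeta|)$. For $m\ge m_1$ on $\Sigma_-$, Lemmas~\ref{geom} and~\ref{first} give
\[
|2mZ_m-\fq|\ls(L\tau+r^2)(L\tau+r),\qquad|\cR-\Xi_0|\ls(L^2\tau+r)(1+\varpi^2).
\]
Since $\int_{m_1}^M\varpi^2\ls\tau$, the total error is $O(\ell^C|\zeta|^{1/2})$.

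For $j=1$ the same formula holds with $Z,\fq,\cR$ replaced by their time derivatives. By Lemma~\ref{second} the first integral is $O(\cL)$, and where $G$ is not negligible
\[
|D(2mZ_m-\fq)|\ls\cL\tau^{1/2},\qquad|D\cR|\ls L^CW^2(r^{-1}+B).
\]
Since $\int_{m_1}^{\cL\tau}W^2/r\ls\cL\tau^{1/2}$, the total error is $O(\cL\tau^{-1/2})$.
\end{proof}

Integrating \eqref{point} along $\zeta=\varsigma+i(t-t')$, with $\vartheta=\tau(t_*)$, gives
\begin{equation}\label{duhamel}
y_j(t,\varsigma)=y_j\big(t_*,\varsigma+i(t-t_*)\big)-\frac i2\int_{t_*}^t\frac{q_j(t')\,dt'}{\varsigma+i(t-t')}+\int_{t_*}^t\Xi_j\,dt'+O(\vartheta^{6/5-j}).
\end{equation}
At the scale $\tau$ we use it with
\[
\varsigma=\tau L^{-n_1},\qquad t_*<0,\qquad\tau(t_*)=\tau L^{n_2}.
\]
We choose $n_1$ so large, depending on $K$, that the $r$-dependent remainders in \eqref{f3} and \eqref{g1} become negligible when averaged against $G(\cdot,\varsigma)$. For \eqref{f3} this uses \eqref{g1} if $t\le0$ and Lemma~\ref{across} if $t>0$. Since $\log(\varsigma^{1/2}/a)=\frac32L+O(\log L)$, we obtain
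\begin{equation}\label{match}
y_j(t,\varsigma)=\tfrac32Lq_j(t)+O(g\tau^{1-j}\log L).
\end{equation}
Next, $|\partial_ty_1|\ls\|Z_{tt}\|(\Re\zeta)^{-1/2}$. So if $n_2$ is large enough, \eqref{point} gives
\begin{equation}\label{free}
|\partial_\zeta y_1(t_*,\zeta)|\le L^{-10}/\tau\qquad\text{for }\Re\zeta\gtrsim\varsigma,\ |\zeta|\asymp\tau(t_*).
\end{equation}

\subsection{The neck closes}
\begin{lemma}\label{closing}
If both sets of assumptions hold on $[-\tau_0,t]$, then $q_1(t)=g\big(F_\lambda'(x)+O(L_0^{-3/4})\big)$.
\end{lemma}
\begin{proof}
Let $Y(t)=y_1(t,\varsigma(t))$. Suppose first that $\tau\ge\tau_0L_0^{-3n_2}$, and use \eqref{duhamel} with $t_*=-\tau_0$. By Lemma~\ref{init} the first term is $F_\lambda'(x)+O(L_0^{-n_1})$. The integral is $O(g\log L)$. So $Y=F_\lambda'(x)+O(L_0^{-1}\log L_0)$, and \eqref{match} gives the claim.

For later times let $t_1\le t_2$ with $\tau(t_1)\le2\tau(t_2)$. We subtract the two formulas \eqref{duhamel}, with the same $t_*$. By \eqref{free}, the first terms differ by $O(L^{-10})$. For constant $q_1$ the integral term equals $\frac12q_1\log\big(\varsigma/(\varsigma+i(t-t_*))\big)$. Hence
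\begin{equation}\label{step}
Y(t_2)-Y(t_1)=-\tfrac12q_1(t_2)\big(L(t_2)-L(t_1)\big)+O\Big(\frac gL+\log L\operatorname*{osc}_{[t_*,t_2]}q_1\Big).
\end{equation}
This is valid whenever $\tau L^{n_2}\le\tau_0$, and we use it twice.

The bound $|q_1|\le C_1g$ shows that $Y$ changes by $O(g\log L)$ when $\tau$ is halved. The interval $[t_*,t_2]$ contains $O(\log L)$ such steps. So \eqref{match} gives $\operatorname{osc}q_1\ls gL^{-1}\log^2L$ once $\tau\le2\tau_0L_0^{-3n_2}$.

Insert this bound and \eqref{match} into \eqref{step}. Then $L^{1/3}Y$ changes by $O(L_0^{1/3}L^{-2}\log^3L)$ when $\tau$ is halved. Summation gives
\[
L^{1/3}Y=L_0^{1/3}\big(F_\lambda'(1)+O(L_0^{-1}\log^3L_0)\big),
\]
and the claim follows from \eqref{match}.
\end{proof}

We measure the deviation from \eqref{ref} by
\[
d=(d_1,d_2)=\Big(\frac{q-q_*}{g\tau},\ \frac{a-a_*}{g\tau^2}\Big)\in\mathbb C\times\mathbb R .
\]
Let $\eta>0$ be small, depending only on $F_0$.

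\begin{lemma}[Choice of $\lambda$]\label{shoot}
For each $\eps$ there is $\lambda$ such that the solution is smooth on $[-\tau_0,0]$ and satisfies there both sets of assumptions, $|d|<\eta$ and $E_1\le\tau_0^{1/2}$.
\end{lemma}
\begin{proof}
Initially $|d|=o(1)$. While $|d|\le\eta$, all assumptions improve:
\begin{itemize}
\item The bounds on $a$ and $q$ are strict by the choice of $C_1$.
\item Lemmas~\ref{first}, \ref{second}, \ref{E2} and~\ref{closing} improve those on $Z(0)$, $Z_t$, $E_2$ and $q_1$.
\item Integrating $E_2^{1/2}$ in time gives $E_1\le\tau_0^{1/2}$, and then $\|Z\|\ls\tau_0$.
\item By \eqref{f1}, $Z$ is small for $\varrho\le\tau$. By \eqref{f4} it is Lipschitz in $s$ elsewhere. So $\|Z\|_{L^\infty}=o(1)$.
\end{itemize}
Since $\tau\ge\eps$, Lemma~\ref{local} continues the solution smoothly.

We now use Wa\.zewski's argument. By Lemmas~\ref{first}, \ref{second} and~\ref{closing},
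\[
\tau d_1'=d_1+o(1),\qquad\tau d_2'=2d_2-\Im d_1+o(1).
\]
So $|d|$ has positive derivative when $|d|=\eta$. Suppose that for every $\lambda$ this value is reached at a first time $t(\lambda)\le0$. Then $\lambda\mapsto d(t(\lambda))$ is a continuous map from the ball $|\lambda|\le L_0^{-1/2}$ to a sphere.

For $\tau\ge\tau_0/L_0$, integrating Lemma~\ref{closing} twice gives
\[
\Big(\frac\tau{\tau_0}d_1,\ \frac{\tau^2}{\tau_0^2}d_2\Big)=\Big((F_\lambda-F_0)(x),\ \lambda_3-\int_0^x\Im(F_\lambda-F_0)\Big)+O(L_0^{-3/4}).
\]
The main term is linear in $\lambda$, and it is invertible at $x=1$. If $|\lambda|=L_0^{-1/2}$, the exit therefore occurs in this range of $\tau$, at $x=1-o(1)$. So on the boundary of the ball our map is homotopic, through nonvanishing maps, to an invertible linear map. It has degree $\pm1$ there, which is impossible.
\end{proof}

\subsection{The neck reopens}
\begin{lemma}\label{opening}
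The solution of Lemma~\ref{shoot} is smooth and satisfies Assumptions~\ref{A1} on $[0,\tau_0^2]$.
\end{lemma}
\begin{proof}
Suppose that the assumptions hold up to a time $t_1>0$, and evaluate $\tau,L,g,\varsigma,t_*$ at $t_1$. Lemma~\ref{across} gives $E_1=o(1)$. The bounds on $Z$ improve as before. It remains to improve those on $q$ and $a$. We claim that
\begin{equation}\label{reflect}
y_0(t_1,\varsigma)-2y_0(-t_1,\varsigma)+y_0(-3t_1,\varsigma)=O(g\tau\log L).
\end{equation}
To prove it, take this second difference of each term in \eqref{duhamel}.

\emph{The first term.} By \eqref{point},
\[
\partial_\zeta y_0(t_*,\zeta)=-iy_1(t_*,\zeta)+\frac{q(t_*)}{2\zeta}+i\Xi_0(t_*)+O(\vartheta^{1/5}).
\]
By \eqref{free} this varies by $O(L^{-10})$ over the relevant values of $\zeta$. The contribution is $O(\tau L^{-10})$.

\emph{The integral of $q$.} The times $t'\ge-6\tau$ contribute $O(g\tau\log L)$. For $t'\le-6\tau$ the second difference of the kernel is $O(\tau^2|t'|^{-3})$, and $|q(t')|\ls g|t'|$. These times contribute $O(g\tau)$.

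\emph{The integral of $\Xi_0$.} We express $\Xi_0$ by \eqref{point}, with $\vartheta=4\tau$ and $\zeta=\vartheta^{1/2}$. On $[-3t_1,t_1]$ the function $Z$ varies by $O(\tau)$ in $L^2$. By Lemmas~\ref{E2} and~\ref{across}, $(A,H_t)$ varies by $O(\cL\tau^{1/2})$. Also $\|G\|\ls\tau^{-1/4}$ and $\|\partial_\zeta G\|\ls\tau^{-3/4}$, and the term $w\omega$ in $v_t$ contributes $O(\tau^{1/4})$. So $\Xi_0$ varies by $O(\tau^{1/5})$, and the contribution is $O(\tau^{6/5})$.

This proves \eqref{reflect}. By \eqref{match} and Lemma~\ref{shoot},
\[
q(t_1)=2q(-t_1)-q(-3t_1)+o(g\tau)=g\,t_1F_0'(1)+O(\eta g\tau).
\]
Integrating $a'=-\Im q+O(\tau^{5/4})$ from $0$ gives
\[
a(t_1)=g(\eps^2+c_*t_1^2)+O(\eta g\tau^2).
\]
The constants in the last two error terms are absolute. So the bounds on $q$ and $a$ are strict, and Lemma~\ref{local} completes the proof.
\end{proof}

\subsection{The two continuations}
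\begin{theorem}[Non-uniqueness after blow-up]\label{main}
Let $\rho,\mu,k_b,c_0>0$. There are times $0<T<T_1$ and a smooth embedded closed surface $\Gamma_0$ of genus zero, with arbitrarily small bending energy, such that the following holds for \eqref{NS} with $\Gamma(0)=\Gamma_0$ and $\bu(0)=0$.
\begin{enumerate}
\item[(i)] The unique smooth solution exists on $[0,T)$ and is embedded. Its neck radius satisfies
\[
a(t)\asymp(T-t)^2|\log(T-t)|^{-4/3}\qquad\text{as }t\uparrow T .
\]
At the neck, $|\bH|\asymp1/a$ and $|E(\bu)|\asymp1/(T-t)$. The surface converges to two convex surfaces that touch at one point.
\item[(ii)] This solution extends to a strong solution on $[0,T_1]$, with singular time $T$, in which $\Gamma(t)$ is a single embedded sphere for $t>T$. Its neck radius is comparable to $(t-T)^2|\log(t-T)|^{-4/3}$ as $t\downarrow T$. It is a limit of smooth solutions on $[0,T_1]$ whose initial surfaces converge to $\Gamma_0$ in $C^\infty$.
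\item[(iii)] It also extends to a strong solution on $[0,T_1]$, with singular time $T$, in which $\Gamma(t)$ consists of two disjoint convex surfaces for $t>T$. Their distance is comparable to $(t-T)^2|\log(t-T)|^{-1/3}$ as $t\downarrow T$.
\end{enumerate}
Both extensions have bounded velocity and satisfy the energy equality on $[0,T_1]$.
\end{theorem}
\begin{proof}
We keep the normalized time, in which the interval is $[-\tau_0,\tau_0^2]$ and the singular time is $0$.

\emph{Step 1: the connected solution.} Let $\eps\to0$ along a sequence for which the parameters $\lambda$ of Lemma~\ref{shoot} converge. The initial surfaces converge in $C^\infty$ to a surface $\Gamma_0$ with energy $O(\tau_0^3)$. We identify the intervals $[0,M]$ by dilations, which tend to the identity.

For $t<0$, Lemmas~\ref{local} and~\ref{first} give local convergence in $C^\infty$ to the smooth solution that starts from $\Gamma_0$. On the whole interval, $\bu$ and $H$ are equicontinuous in $m$ by Lemma~\ref{first}, and uniformly Lipschitz in time with values in $L^2$. So a subsequence converges uniformly, and $(A,H_t)$ converges weakly.

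For $t\ne0$ the bounds \eqref{f4} are locally uniform. They control $\bu$ and $H$ in $H^2$, and $p$ in $H^1$. We can therefore pass to the limit in \eqref{kin1}, \eqref{kin2} and \eqref{mom}. The limit is a strong solution, and it inherits our bounds with $\tau=|t|$. At the waist $\kappa=1/a$ and $e=a'/a$. This proves (i) and (ii).

\emph{Step 2: the state at $t=0$.} Here $a=0$ and $r\sin\theta=\int_0^mH\cos\theta$. So the upper half is a closed convex surface, with a second pole at $m=0$.

As $E_2^{1/2}$ is integrable in time, $(A,H_t)$ converges in $L^2$ as $t\uparrow0$, and \eqref{kin2}, \eqref{mom} and \eqref{mean} hold in the limit. By Lemma~\ref{first} and its proof, the fluxes $\fq$, $rw$ and $rA\cdot\bt$ vanish at $m=0$. So there is no point source at the new pole. The closed upper surface is thus of class $H^4$, with a divergence-free velocity in $H^2$. The pair $(A,H_t)$ that \eqref{NS} assigns to this state is the limit from $t<0$.

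Write this surface as a radial graph, and mollify the graph function and $v$. Restore the area by a dilation, restore $\int Hv=0$ by adding a constant to $v$, and recover $w$ from \eqref{kin1}. We obtain a sequence of smooth axisymmetric data that converges in $H^4\times H^2$. Along it, $(A,H_t,P,Q_1)$ converges in $L^2$. Below, $o(1)$ refers to this sequence.

\emph{Step 3: the disconnected solution.} Solve \eqref{NS} for $t\ge0$ with these data. While $\|Z\|_{L^\infty}\le\delta_*$ and $E_1\le1$, the surface is convex, and the arguments given for $\Sigma_+$ apply at both poles. So \eqref{f4} holds with $W=1$ and without logarithms. Lemma~\ref{identity} holds for $j=1$ with $\chi=0$.

We run the proof of Lemma~\ref{across} with the solution of Step~1 on $[-t_1,0)$ and the new solution on $[0,t_2]$. For fixed $t_1$, the only additional terms are the jumps of $\cD$ and of $\int(P-P^0)\Theta$ at $t=0$. They are $o(1)$ by Step~2. So the conclusion of that lemma holds up to $o(1)$.

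With $t_1=\tau_0^2$ this keeps $E_1$ small, and hence also $\|Z\|_{L^\infty}$. By Lemma~\ref{local} the solutions exist on $[0,\tau_0^2]$. As in Step~1, a subsequence converges. The limit and its mirror image continue the solution.

It remains to show that the two components separate. Fix $t_1\in(0,\tau_0^2]$. For $0\le t\le t_1$, interpolation between $\|Z(t)-Z|_{t=0}\|\ls t$ and $|Z_s|\ls1$ gives $|Z|\ls r+t^{1/2}+o(1)$ near $m=0$. Also $\cR=\cR|_{m=0}+O(r)$. Thus \eqref{point} holds for $j=0$ with $q=0$ and $\Xi_0=\cR|_{m=0}$, up to $o(1)$. The proof of \eqref{reflect} then applies unchanged.

Integrating \eqref{schr} from the pole gives $Z=Z|_{m=0}+O\big(r^2+r\|(A,H_t)\|_{L^2(0,m)}\big)$. This replaces \eqref{f3} at time $t_1$. In the limit, \eqref{reflect} and \eqref{match} yield
\[
Z(0,t_1)=\tfrac32L\big(2q(-t_1)-q(-3t_1)\big)+O(g\,t_1\log L)=\tfrac32Lg\,t_1\big(F_0'(1)+O(\eta)\big).
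\]
The lowest point of the upper component therefore rises with speed
\[
v(0,t_1)=-\Im Z(0,t_1)=3c_*Lg\,t_1(1+O(\eta)).
\]
Since $Lg=\frac23(L_0/L)^{1/3}$, integration in time proves (iii). The velocity bound follows from $\|Z\|_{L^\infty}\le\delta_*$ and \eqref{kin1}. The energy equality was noted after Definition~\ref{strong}.
\end{proof}

\section{Brief Summary and Outlook}
\textbf{Brief Summary:} On a freely evolving surface, smooth data at rest can produce a singularity after which neither the motion nor the topology is determined. The energy equality does not select a continuation. This sets a limit on any extension of the error analysis of \cite{EM,ORS} to \eqref{NS}. Regularity on a given time interval cannot be deduced from smooth data of small energy, and past a pinching time one must first specify which solution a scheme should approximate.

\textbf{Outlook:}
\begin{itemize}
\item Our data are tuned so that $a$ and $q$ vanish together. We do not claim that non-uniqueness is stable under perturbation.
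\item We obtain the continuations for a short time, with surfaces of class $H^4$. Their higher regularity and long-time behaviour are not addressed.
\item The Gaussian curvature term of the Helfrich energy does not enter \eqref{NS}, but it takes different values on the two continuations. It is a natural candidate for a selection rule.
\item The case $c_0=0$, a volume constraint and a surrounding fluid are not covered.
\end{itemize}

\appendix
\section{Smooth solutions}
\begin{proof}[Proof of Lemma~\ref{local}]
Write $\bu=\bu_T+v\bn$, and let $\partial^\circ$ be the normal time derivative. In our class $\bu_T=\nabla\phi$ with $\Delta\phi=Hv$. Let $\mathcal Y=(\bH,v,\bu_T,\nabla\bu_T)$. The evolution of $H$, the normal part of the momentum equation, and its divergence read
\begin{equation}\label{sys}
\partial^\circ H=\Delta v+|\bH|^2v,\qquad\partial^\circ v=-\Delta H-2\bu_T\cdot\nabla v+N_0,\qquad\Delta p-H^2p=N_2 .
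\end{equation}
Here $N_0$ is a polynomial in $\mathcal Y$ and $p$. The term $N_2$ is a sum of products of entries of $\mathcal Y$ that carry at most two derivatives in total.

\emph{A priori bounds.} Suppose that $\mathcal Y$ and $p$ are bounded. The metrics are then uniformly equivalent. For even $n$ put
\[
\mathcal X_n=1+\|\Delta^{n/2}H\|_{L^2}+\|\Delta^{n/2}v\|_{L^2}.
\]
We use the interpolation inequality $\|\nabla^iS\|_{L^{2n/i}}\ls\|S\|_{L^\infty}^{1-i/n}\|\nabla^nS\|_{L^2}^{i/n}$ for tensors on closed manifolds \cite[Section 12]{Ha}. It bounds any product of entries of $(\mathcal Y,p)$ that carries at most $n$ derivatives by $C(1+\|(\mathcal Y,p)\|_{H^n})$ in $L^2$.

Apply this to Simons' identity $\Delta\bH=\nabla^2H+\bH*\bH*\bH$, to $\Delta\phi=Hv$, and to the equation for $p$. After integration by parts we get $\|(\mathcal Y,p)\|_{H^n}\ls\mathcal X_n$.

Now apply $\Delta^{n/2}$ to the first two equations in \eqref{sys}, and test with $\Delta^{n/2}H$ and $\Delta^{n/2}v$. The leading terms cancel. The transport term is integrated by parts. The commutators with $\partial^\circ$ and $\bu_T\cdot\nabla$ are products of the kind just estimated. Thus $\mathcal X_n'\ls\mathcal X_n$, and all derivatives stay bounded. The solution then has a smooth limit at the end of the interval, from which it can be restarted.

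\emph{Existence.} For $\iota>0$ let the surface move with normal velocity $v-\iota\Delta H$, and add $-\iota\Delta^2v$ to the equation for $v$. Define $\phi$ by $\Delta\phi=Hv-\overline{Hv}$, where the bar denotes the mean, and define $p$ by \eqref{sys}.

For a normal graph over the initial surface, this is a quasilinear parabolic system of order four. Its principal part is triangular, and its nonlocal terms are of lower order. It has a unique smooth local solution \cite[Chapter 8]{Lu}, which keeps the symmetries.

In the estimate above, the new leading terms are dissipative and absorb the other terms that contain $\iota$. Since $\mathcal X_4$ controls $\mathcal Y$ and $p$ in $L^\infty$ for a short time, the existence time and all bounds are independent of $\iota$.

Let $\iota\to0$. The residual of the momentum equation is then tangential and meridional, and hence a gradient. By the equation for $p$, its divergence is $\partial^\bullet\dv_\Gamma\bu=-\frac d{dt}\overline{Hv}$. This is constant in space and has integral zero. So the residual vanishes, and $\dv_\Gamma\bu$ remains zero.
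\end{proof}

\begin{thebibliography}{99}\footnotesize
\bibitem{ALP} H. Abels, Y. Liu and A. Poiatti, \emph{Local well-posedness of a model for fluidic elastic membranes}, arXiv:2612.15800.
\bibitem{AD} M. Arroyo and A. DeSimone, \emph{Relaxation dynamics of fluid membranes}, Phys. Rev. E 79 (2009).
\bibitem{BHK} J. B. van den Berg, J. Hulshof and J. R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. 63 (2003).
\bibitem{BDH} M. Bertsch, R. Dal Passo and R. van der Hout, \emph{Nonuniqueness for the heat flow of harmonic maps on the disk}, Arch. Ration. Mech. Anal. 161 (2002).
\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).
\bibitem{EM} C. M. Elliott and A. Mavrakis, \emph{A fully discrete surface finite element method for the Navier--Stokes equations on evolving surfaces with prescribed normal velocity}, arXiv:2512.11737.
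\bibitem{FMRWZ} B. Fourcade, L. Miao, M. Rao, M. Wortis and R. K. P. Zia, \emph{Scaling analysis of narrow necks in curvature models of fluid lipid-bilayer vesicles}, Phys. Rev. E 49 (1994).
\bibitem{GN} H. Garcke and R. N\"urnberg, \emph{A parametric finite element method for the incompressible Navier--Stokes equations on an evolving surface}, arXiv:2508.19198.
\bibitem{Ha} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem{HZE} D. Hu, P. Zhang and W. E, \emph{Continuum theory of a moving membrane}, Phys. Rev. E 75 (2007).
\bibitem{JOR} T. Jankuhn, M. A. Olshanskii and A. Reusken, \emph{Incompressible fluid problems on embedded surfaces: modeling and variational formulations}, Interfaces Free Bound. 20 (2018).
\bibitem{JXYZ} J. Jendrej, J. Xu, X. Yuan and L. Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.
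\bibitem{KV} V. Krause and A. Voigt, \emph{A numerical approach for fluid deformable surfaces with conserved enclosed volume}, arXiv:2210.03585.
\bibitem{Lu} A. Lunardi, \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.
\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blow up dynamics for smooth equivariant solutions to the energy critical Schr\"odinger map}, arXiv:1106.0912.
\bibitem{ORS} M. A. Olshanskii, A. Reusken and P. Schwering, \emph{An Eulerian finite element method for tangential Navier--Stokes equations on evolving surfaces}, Math. Comp. 93 (2024).
\bibitem{ORZ} M. A. Olshanskii, A. Reusken and A. Zhiliakov, \emph{Tangential Navier--Stokes equations on evolving surfaces: analysis and simulations}, Math. Models Methods Appl. Sci. 32 (2022).
\bibitem{RS} P. Rapha\"el and R. Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE 7 (2014).
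\bibitem{RNV} S. Reuther, I. Nitschke and A. Voigt, \emph{A numerical approach for fluid deformable surfaces}, J. Fluid Mech. 900 (2020).
\bibitem{SBL} U. Seifert, K. Berndl and R. Lipowsky, \emph{Shape transformations of vesicles: phase diagram for spontaneous-curvature and bilayer-coupling models}, Phys. Rev. A 44 (1991).
\bibitem{SW} G. Simonett and M. Wilke, \emph{$H^\infty$-calculus for the surface Stokes operator and applications}, J. Math. Fluid Mech. 24 (2022).
\bibitem{To} P. Topping, \emph{Reverse bubbling and nonuniqueness in the harmonic map flow}, Int. Math. Res. Not. (2002).
\bibitem{WZZ} W. Wang, P. Zhang and Z. Zhang, \emph{Well-posedness of hydrodynamics on the moving elastic surface}, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{Wh} G. Wheeler, \emph{Pinchoff by surface diffusion}, arXiv:2608.21882.
\end{thebibliography}
\end{document}
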